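\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{introA}{Theorem \ref{thm_C2}}
\newtheorem*{introB}{Theorem \ref{thm_KL}}
\newtheorem*{introC}{Theorem \ref{thm_lattice}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\zem}{\mathfrak{Z}}
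\newcommand{\Nich}{\mathfrak{N}}
\newcommand{\NichOf}{\mathfrak{B}}
\newcommand{\spl}{\mathfrak{l}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\YD}[1]{{}_{#1}^{#1}\mathcal{YD}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Simple kernels of screening operators and the\\ logarithmic Kazhdan--Lusztig conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\W$ be the joint kernel of screening operators on a vertex operator algebra $\V$, with charges in a half-space. Creutzig, Lentner and Rupert conjectured that, when the Nichols algebra of the screenings is finite-dimensional, $\W$ inherits $C_2$-cofiniteness from $\V$ and its modules are the Yetter--Drinfeld modules over this Nichols algebra.

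We prove that $\W$ inherits $C_2$-cofiniteness whenever it is simple. If in addition $\V$ is strongly rational and $\W$ is $\Z_{\geq0}$-graded and self-contragredient, then the Nichols algebra is automatically finite-dimensional, and the conjectured braided equivalence holds for all non-resonant screenings.

For a lattice vertex algebra with exponential screenings along a basis we obtain a complete answer: the equivalence holds if and only if $\W$ is simple, if and only if the Gram matrix satisfies an explicit condition. This gives $C_2$-cofinite vertex operator algebras attached to exceptional Nichols algebras, together with their modular tensor categories.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Kazhdan and Lusztig identified a braided tensor category of modules over an affine Lie algebra with a category of modules over a quantum group. A logarithmic version was proposed in \cite{FGST06,FT10}. It relates a small quantum group to a vertex operator algebra (VOA) with non-semisimple representation theory, which is cut out of a lattice VOA by screening operators. Semikhatov and Tipunin \cite{ST12} recognized the algebra of screenings as a Nichols algebra, and suggested that other finite-dimensional Nichols algebras can replace the quantum Borel part.

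Creutzig, Lentner and Rupert stated this expectation in general form \cite[Conjecture 1.2]{CLR23}. Given a VOA $\V$ with module category $\CC$ and screening operators with joint kernel $\W\subset\V$, they predict that
\begin{enumerate}[a)]
\item the screenings generate a Nichols algebra $\Nich$ in $\CC$;
\item if $\Nich$ is finite-dimensional and $\V$ is $C_2$-cofinite, then $\W$ is $C_2$-cofinite;
\item $\Rep(\W)$ is braided equivalent to the category $\YD{\Nich}(\CC)$ of Yetter--Drinfeld modules.
\end{enumerate}
They caution that c) has to be weakened when rigidity fails. Indeed c) forces $\W$ to be simple, because the tensor unit of $\YD{\Nich}(\CC)$ is simple. This article shows that simplicity is essentially the only obstruction.

\subsection{Kernels of screenings in general}

We work under Assumption \ref{setting}. The VOA $\V$ is simple, $C_2$-cofinite and of CFT type before its conformal vector is shifted by a background charge. It contains a lattice VOA, possibly only of rank one. The screenings come from vectors $s_i$ in simple $\V$-modules $X_i$, and their charges $\alpha_i$ lie in an open half-space. We put $X=\bigoplus_iX_i$ and write $\NichOf(X)$ for its Nichols algebra.

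\begin{introA}
If $\W$ is simple, then $\W$ is $C_2$-cofinite.
\end{introA}

This needs neither rationality of $\V$ nor any information on the Nichols algebra. For the next result, call the screenings \emph{non-resonant} if no fusion product $X_{i_1}\boxtimes\cdots\boxtimes X_{i_n}$ with $n\geq2$ contains a nonzero vector of weight one and charge $\alpha_{i_1}+\dots+\alpha_{i_n}$. This plays the role of the convergence condition under which a) was proved for lattices in \cite{Len21}.

\begin{introB}
Let $\V$ be strongly rational, and let $\W$ be simple, $\Z_{\geq0}$-graded and self-contragredient. Then $\NichOf(X)$ is finite-dimensional. There is a Hopf algebra $\Nich$ in $\CC=\Rep(\V)$ such that the twisted $\V$-modules over $\W$ form the tensor category $\Rep(\Nich)(\CC)$, and
\[ \Rep(\W)\cong\YD{\Nich}(\CC) \]
as braided tensor categories. If the screenings are non-resonant, then $\Nich=\NichOf(X)$.
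\end{introB}

Here $\CC$ need not be pointed and the $X_i$ need not be invertible. The statement on twisted modules is the categorical form of a) that was asked for in the introduction of \cite{Len25}.

\subsection{Free field realizations}

For lattices we can decide when the hypotheses hold. Let $\V=V_L$, and let the screenings be the exponentials $e^{\alpha_i}$ for a basis $\alpha_1,\dots,\alpha_r\in L^*$ of $\R\otimes L$. Call the basis \emph{admissible} if it and all its images under the reflections of the Weyl groupoid satisfy
\[ (\alpha_i,\alpha_i)=2/p_i\ \text{ with } p_i\in\Z_{\geq2},\qquad p_i(\alpha_i,\alpha_j)\notin\Z_{>0}\ \text{ for } i\neq j. \]
This is a finite check on the Gram matrix.

\begin{introC}
The following are equivalent.
\begin{enumerate}[(1)]
\item $\W$ is simple.
\item The basis is admissible.
\item $\NichOf(X)$ is finite-dimensional, $\W$ is $C_2$-cofinite, self-contragredient and of CFT type, and $\Rep(\W)\cong\YD{\NichOf(X)}(\Rep V_L)$ as braided tensor categories.
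\end{enumerate}
\end{introC}

Rescaled root systems are admissible and give the Feigin--Tipunin algebras. There are also admissible bases that do not come from a Lie algebra. Section \ref{sec_examples} lists four sporadic ones, of types $\mathfrak{osp}(3|2)$, $\mathfrak{ufo}(8)$, $\mathfrak{brj}(2;5)$ and $\mathfrak{g}(2,3)$, with central charges $-55$, $-126$, $-364$ and $-150$.

\subsection{Earlier work and methods}

For the triplet algebra, $C_2$-cofiniteness was proved in \cite{AM08} and the equivalence in \cite{GN,CLR23}. A correspondence between affine $\mathfrak{sl}_2$ and quantum $\mathfrak{sl}_{2|1}$ is treated in \cite{CL26}. Sugimoto proved that the simply-laced Feigin--Tipunin algebras are simple for $p\geq h-1$ \cite{Su21,Su23}, see also \cite{LS24}.

The general theorems of \cite{CLR23} take the abelian category $\Rep(\W)$ as input. The result closest to ours is due to Lentner \cite{Len25}. He proves c) for lattice VOAs, assuming that $\Rep(\W)$ is a finite rigid braided category in which $\V$ has Frobenius--Perron dimension $\dim\NichOf(X)$. From \cite{CLR23} we take the description of $\Rep(\W)$ as a relative Drinfeld center. From \cite{Len25} we take the idea of detecting the Nichols algebra through extensions of twisted modules, and the suggestion to construct these with the deformation of \cite{Li97,AM09a}. A Galois-theoretic argument replaces the assumption on dimensions.

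The proof of Theorem \ref{thm_C2} regards $\V$ as the localization of $\W$ at one exponential $e^\beta$, as is done in inverse Hamiltonian reduction \cite{Ad19}. Simplicity provides an analogue of the Bernstein--Sato polynomial, which shows that no nonzero weak $\W$-module is lost under localization. Finiteness then descends from $\V$. We use the test module of \cite{Li99,Mi04}, the inversion of a commutative field as in \cite{MSV99}, and a polynomial continuation in the style of \cite{Ma00}.

Gram matrices compatible with the Weyl groupoid, and the invariance of their central charge, were studied in \cite{S11,ST13,FL22}. For admissible bases we show that a reflection induces an isomorphism of the kernels themselves, and we deduce simplicity from a product formula.

Theorem \ref{thm_KL}, and with it part (3) of Theorem \ref{thm_lattice}, uses the recent rigidity theorem of McRae \cite{McR26}. Theorem \ref{thm_C2} and the equivalence of (1) and (2) do not.

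\subsection{Outlook}

Two parts of the conjecture remain open. We obtain a) only in categorical form, and we do not study iterated screening integrals. We also say nothing about b) when $\W$ is not simple.

\begin{problem}
Is $\W$ still $C_2$-cofinite if $\NichOf(X)$ is finite-dimensional but $\W$ is not simple? Is there a numerical criterion for simplicity when $\V$ is not a lattice VOA?
\end{problem}

\section{Kernels of screening operators}

\subsection{Definitions}

We write $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. A \emph{module} is a grading-restricted generalized module, while a \emph{weak module} carries no grading. A VOA is \emph{strongly rational} if it is simple, self-contragredient, of CFT type, $C_2$-cofinite and rational.

\begin{assumption}\label{setting}
Throughout the article the following data are fixed.
\begin{enumerate}[a)]
\item A simple $C_2$-cofinite VOA $(\V,\omega^0)$ of CFT type. It contains the VOA $V_L$ of a positive definite even lattice $L\neq0$, whose currents $\h=\R\otimes L$ are primary of weight one.
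\item A vector $Q\in\h$ whose zero mode has integer eigenvalues on $\V$. From now on weights refer to the conformal vector $\omega=\omega^0+Q_{-2}\one$.
\item Simple $\V$-modules $X_1,\dots,X_r$ and primary vectors $s_i\in X_i$ of weight one and $\h$-charge $\alpha_i$. The $\alpha_i$ lie in an open half-space.
\end{enumerate}
\end{assumption}

The shift does not change $L_{-1}$, so it changes neither the modules nor their braided tensor category. Strong rationality of $\V$ always refers to $\omega^0$. The half-space condition is automatic if every $s_i$ has $\omega^0$-weight less than one, since then $(\alpha_i,Q)<0$.

Let $\pi_\mu$ be the Fock module generated by $e^\mu$. This vector has weight
\[ h(\mu)=\tfrac12(\mu,\mu)-(\mu,Q). \]
Every $\V$-module is a finite sum $\bigoplus_{\kappa\in L^*/L}K_\kappa\otimes V_{\kappa+L}$, and the commutant of $\h$ in $\V$ is of CFT type. This has two consequences.
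\begin{enumerate}[(F1)]
\item In a given module, vectors of charge $\kappa$ have weight at least $h(\kappa)$ minus a constant.
\item For $\mu\in L$, the lowest weight space of the charge $\mu$ part of $\V$ is $\C e^\mu$.
\end{enumerate}

If $N$ is a $\V$-module with integer weights, then $\V\oplus N$ is a vertex algebra in which $N$ is an ideal of square zero \cite{Li94}. The \emph{screening operator} of a primary vector $s\in N$ of weight one is
\begin{equation}\label{eq_screening}
\zem_s=s_{(0)}:\V\to N,\qquad a\mapsto\Res_z e^{zL_{-1}}Y_N(a,-z)s .
\end{equation}
It is a derivation that kills $\omega$. We put
\[ \W=\bigcap_i\ker\zem_{s_i},\qquad X=\bigoplus_iX_i . \]
Then $\W$ is a subVOA of $(\V,\omega)$, graded by charge. We identify isomorphic $X_i$ and discard redundant screenings, so that the $\zem_{s_i}$ are linearly independent.

\subsection{Vectors of large charge}

Fix $\beta\in L$ with $(\beta,\alpha_i)>0$ for all $i$. On every module
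\begin{equation}\label{eq_vertexop}
Y(e^\beta,z)=\exp\Big(\sum_{n>0}\frac{\beta_{-n}}{n}z^n\Big)\exp\Big(-\sum_{n>0}\frac{\beta_n}{n}z^{-n}\Big)\,T\,z^{\beta_0},
\end{equation}
where $T$ is invertible and shifts the charge by $\beta$. We normalize $e^{k\beta}=T^k\one$.

\begin{lemma}\label{lm_cone}
For every $a\in\V$ we have $T^ka\in\W$ for $k\gg0$.
\end{lemma}
\begin{proof}
Let $a$ be homogeneous of charge $\mu$. Then $\zem_{s_i}T^ka$ has charge $\mu+k\beta+\alpha_i$ and weight $h(\mu+k\beta)+\mathrm{const}$. The difference $h(\mu+k\beta+\alpha_i)-h(\mu+k\beta)$ equals $k(\beta,\alpha_i)+\mathrm{const}$ and tends to infinity. Now apply (F1).
\end{proof}

We replace $\beta$ by a multiple, so that $e^{k\beta}\in\W$ for all $k\geq0$. For a $\V$-module $N$, let $\Der(N)$ be the space of derivations $\V\to N$ that vanish on $\W$. These maps are $\W$-linear, so they preserve weights.

\begin{lemma}\label{lm_derivations}
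The space $\Der(N)$ is spanned by screening operators of vectors whose charge $\gamma$ satisfies $(\beta,\gamma)>0$.
\end{lemma}
\begin{proof}
Since $\V$ is finitely generated and $\W$ is graded, $\Der(N)$ is graded by charge. Let $D\neq0$ have charge $\gamma$, and put $y=D(\beta_{-1}\one)$. This vector is primary of weight one, because $D\one=0$.

If $y=0$, then $D$ commutes with the modes of $\beta$ and $e^\beta$, hence with $T$, and Lemma \ref{lm_cone} gives $D=0$. So $y\neq0$, and by \eqref{eq_vertexop} the series $Y(e^\beta,z)y$ has a nonzero term of degree at most $(\beta,\gamma)$.

On the other hand $\beta_ne^\beta\in\W$ for $n\geq-1$. Applying $D$ gives $y_{(n)}e^\beta=0$ for these $n$, so $Y(e^\beta,z)y\in zN[[z]]$ by skew-symmetry. Hence $(\beta,\gamma)>0$. Finally $D(\beta_0a)=\beta_0Da+y_{(0)}a$ shows that $\zem_y=-(\beta,\gamma)D$.
\end{proof}

\section{\texorpdfstring{$C_2$}{C2}-cofiniteness by localization}

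\subsection{A growth estimate}

We write $\ord$ for the lowest degree occurring in a Laurent series.

\begin{lemma}\label{lm_growth}
Let $\W$ be simple, and let $\phi\neq0$ be a vector in a weak $\W$-module $M$. There is an integer $C$ such that $\ord Y(e^{k\beta},z)\phi\leq Ck$ for all $k\geq1$.
\end{lemma}
\begin{proof}
Put $o(a)=\ord Y(a,z)\phi$. The elements with $Y(a,z)\phi=0$ form a proper ideal, so $o(a)$ is finite for $0\neq a\in\W$.

The ideal generated by $e^\beta$ contains $\one$. By (F2) there is therefore a homogeneous $w\in\W$ of charge $-\beta$, one of whose modes sends $e^\beta$ to $\one$. Let $b(k)$ be the coefficient of $e^{k\beta}$ in $Y(w,1)e^{(k+1)\beta}$. Only the component of $w$ in $\one\otimes\pi_{-\beta}$ contributes to it, so $b$ is a polynomial in $k$. Since $b(0)=1$, there is $k_0$ with $b(k)\neq0$ for all $k\geq k_0$.

Let $k\geq k_0$. By (F2) the most singular term of $Y(w,x)e^{(k+1)\beta}$ is $b(k)e^{k\beta}x^{-n}$ for some $n$. By locality
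\[ (y-z)^nY(w,y)Y(e^{(k+1)\beta},z)\phi\ \in\ y^{o(w)}z^{o(e^{(k+1)\beta})}M[[y,z]]. \]
Here $n=\mathrm{wt}(w)+h((k+1)\beta)-h(k\beta)$, which is positive after enlarging $k_0$. At $y=z$ this series equals $b(k)Y(e^{k\beta},z)\phi$. Hence $o(e^{(k+1)\beta})\leq o(e^{k\beta})-o(w)$, and the claim follows by induction.
\end{proof}

\subsection{Localizing weak modules}

\begin{lemma}\label{lm_localization}
Let $\widetilde\W\subset\widetilde\V$ be vertex algebras, and let $u\in\widetilde\W$ satisfy $u_{(j)}u=0$ for $j\geq0$. Assume that
\begin{itemize}
\item the $u_{(j)}$ with $j\geq0$ are locally nilpotent on $\widetilde\V$;
\item $\tau=u_{(-1)}$ is bijective on $\widetilde\V$, and $\widetilde\V=\bigcup_k\tau^{-k}\widetilde\W$.
\end{itemize}
Let $M$ be a weak $\widetilde\W$-module on which the $u_{(j)}$ with $j\geq0$ are locally nilpotent, and let $t$ be the operator $u_{(-1)}$ on $M$. Then $M[t^{-1}]$ is a weak $\widetilde\V$-module, functorially in $M$, and $M\to M[t^{-1}]$ is $\widetilde\W$-linear.
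\end{lemma}
\begin{proof}
Let $a\in\widetilde\W$. By the commutator formula, $\ad t$ is nilpotent on $Y(a,z)$. So this field extends to $M[t^{-1}]$ by the finite sum
\[ Y(a,z)\,t^{-k}m=\sum_{i\geq0}\binom{k+i-1}{i}t^{-k-i}\big((\ad t)^iY(a,z)\big)m . \]
An operator on $M[t^{-1}]$ that is killed by a power of $\ad t$ vanishes as soon as it vanishes on the image of $M$. This applies to each coefficient of the Jacobi identity. Thus $M[t^{-1}]$ is a weak $\widetilde\W$-module.

Write $Y(u,z)=u_+(z)+u_-(z)$ as the sum of its regular and singular parts. Consider the operator
\[ \mathcal{L}:\ F(z)\mapsto u_+(z)F(z)+F(z)u_-(z) \]
on fields on $M[t^{-1}]$. For $a\in\widetilde\W$ we have $\mathcal{L}Y(a,z)=Y(\tau a,z)$. The series $u_+(z)=t(1+O(z))$ is invertible, and every vector is killed by a power of $u_-(z)$. Hence $\mathcal{L}$ is invertible, and for all $k\in\Z$
\begin{equation}\label{eq_powers}
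\mathcal{L}^kF(z)=\sum_{i\geq0}\binom ki u_+(z)^{k-i}F(z)\,u_-(z)^i .
\end{equation}
For $a\in\widetilde\V$ define $Y(a,z)=\mathcal{L}^{-k}Y(\tau^ka,z)$, where $k\gg0$.

It remains to verify the Jacobi identity. Fix $a,b\in\widetilde\V$ and a vector $m$. Since $\ad t$ commutes with $\mathcal L$ and is nilpotent on $Y(a,z)$, formula \eqref{eq_powers} shows that every coefficient of
\[ t^{-k-l}\,Y(\tau^ka,z)\,t^lm \]
is a polynomial in $(k,l)\in\Z^2$, and that the order of the pole is bounded independently of $k,l$. The same holds for $\tau^{-k-l}Y(\tau^ka,z)\tau^lb$ in $\widetilde\V$.

Now take a coefficient of the Jacobi identity for $\tau^ka$, $\tau^lb$ and $m$, and multiply it by $t^{-k-l}$. It consists of a bounded number of terms, each polynomial in $(k,l)$. The identity holds for $k,l\gg0$, so it holds for $k=l=0$.
\end{proof}

\subsection{Main theorem of this section}

\begin{theorem}\label{thm_C2}
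If $\W$ is simple, then $\W$ is $C_2$-cofinite.
\end{theorem}
\begin{proof}
Suppose it is not. We proceed in four steps.

\medskip\noindent\emph{Step 1: a test module.}
There are nonzero homogeneous vectors $\phi_n$ in the contragredient module $\W'$ that vanish on $C_2(\W)$ and have weights $d_n\to\infty$. The formula for the contragredient action gives $\ord Y(a,z)\phi_n\geq-2\,\mathrm{wt}(a)$ for homogeneous $a\in\W$.

Consider the sequences $(m_n)$ in $\W'$ for which $\ord Y(a,z)m_n$ is bounded below for each $a\in\W$. By the commutator formula they form a weak $\W$-module. Let $M$ be its quotient by the sequences of finite support, and let $\phi\neq0$ be the class of $(\phi_n)$. The endomorphism $d:(m_n)\mapsto(d_nm_n)$ of $M$ has the two properties
\begin{equation}\label{eq_d}
L_0\phi=d\phi,\qquad f(d)\text{ is invertible for every polynomial }f\neq0 .
\end{equation}

\medskip\noindent\emph{Step 2: making $e^\beta$ commutative.}
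Let $V^-$ be the vertex algebra of the lattice $\Z\bar\beta$ with $(\bar\beta,\bar\beta)=-(\beta,\beta)$. Let $\bar T$ be its shift operator and $\bar\omega$ its conformal vector. The current $\nu=\beta+\bar\beta$ of $\V\otimes V^-$ is isotropic. Put
\[ \widetilde\V=\ker\nu_0\subset\V\otimes V^-,\qquad \widetilde\W=\widetilde\V\cap(\W\otimes V^-),\qquad u=e^\beta\otimes e^{\bar\beta}. \]
On $\widetilde\V$ the field $Y(u,z)$ is given by \eqref{eq_vertexop}, with $\nu$ and $T\otimes\bar T$ in place of $\beta$ and $T$. All operators in this formula commute, and the $\nu_n$ with $n>0$ are locally nilpotent. Therefore the $u_{(j)}$ with $j\geq0$ are locally nilpotent, and $\tau$ is the product of $T\otimes\bar T$ with a locally unipotent operator.

For fixed $a\in\widetilde\V$, the vectors $(T\otimes\bar T)^{-k}\tau^ka$ thus span a finite-dimensional space. Lemma \ref{lm_cone} gives $\tau^ka\in\widetilde\W$ for $k\gg0$. So Lemma \ref{lm_localization} applies to this pair.

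\medskip\noindent\emph{Step 3: the test vector survives.}
Write $Y(u,z)=\sum_ju_jz^j$ on $M\otimes V^-$. The $u_j$ commute, and $Y(u,z)^k=Y(e^{k\beta},z)\otimes Y(e^{k\bar\beta},z)$. By Lemma \ref{lm_growth}
\[ \ord Y(u,z)^k(\phi\otimes\one)\leq Ck . \]
Only finitely many $u_j$ with $j\leq C$ are nonzero on $\phi\otimes\one$. If all of them were nilpotent on this vector, the order would be at least $(C+1)k-\mathrm{const}$. Hence there is a smallest $c$ such that $u_c$ is not nilpotent on $\phi\otimes\one$.

Replace $V^-$ by its simple module generated by $e^\lambda$, where $(\lambda,\bar\beta)=-c$. This multiplies $Y(u,z)$ by $z^{-c}$. Inside the tensor product of $M$ with this module, let $\widetilde M$ be the subspace on which the $u_{(j)}$ with $j\geq0$ are locally nilpotent. It is a $\widetilde\W$-submodule by the commutator formula. It contains $\tilde\phi=\phi\otimes e^\lambda$, and no power of $t=u_{(-1)}$ kills $\tilde\phi$. So $\tilde\phi$ is nonzero in the weak $\widetilde\V$-module $\widetilde M[t^{-1}]$. The endomorphisms $f(d)$ are still invertible there.

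\medskip\noindent\emph{Step 4: the contradiction.}
Only finitely many vectors $u_{(j_1)}\cdots u_{(j_l)}\tilde\phi$ with all $j_i\geq0$ are nonzero in $\widetilde M[t^{-1}]$. Let $\psi$ be one of them for which $\sum_i(j_i+1)$ is maximal. Then $u_-(z)\psi=0$. Also $\bar\beta_n\psi=0$ for $n>0$, because $[\bar\beta_n,u_{(j)}]$ is a multiple of $u_{(j+n)}$.

The identity $\tau(\nu_{-1}\one)=u_{(-2)}\one$ gives $u_+(z)Y(\nu,z)\psi=\partial_zu_+(z)\psi$, so $\nu_n\psi=0$ for $n\geq0$. Thus $\psi$ is a highest weight vector for the two currents $\beta$ and $\bar\beta$.

Let $K$ be the commutant of $\beta$ in $\V$. The vector $\omega+\bar\omega\in\widetilde\W$ is the sum of a conformal vector of $K$ and one of the Heisenberg algebra of $\beta,\bar\beta$. The zero mode of the latter acts on $\psi$ by a scalar. So \eqref{eq_d} gives
\[ L_0^K\psi=(d+\mathrm{const})\psi . \]

Now $K\otimes V_{\Z\beta}$ is the fixed point algebra of the automorphism $\exp(2\pi\mathrm{i}\beta_0/(\beta,\beta))$ of $\V$, which has finite order. By Miyamoto's theorem \cite{Mi15}, a cyclic orbifold of a simple $C_2$-cofinite VOA of CFT type is $C_2$-cofinite. Hence so is $K$. Every cyclic weak $K$-module is then grading-restricted for the unshifted conformal vector \cite{ABD04,Mi04}, and $L_0^K$ preserves its weight spaces. So some nonzero polynomial in $L_0^K$ kills $\psi$. By \eqref{eq_d} this forces $\psi=0$, a contradiction.
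\end{proof}

\section{The category of twisted modules}

In this section $\V$ is strongly rational, and $\W$ is simple, $\Z_{\geq0}$-graded and self-contragredient.

\subsection{The commutative algebra}

By Theorem \ref{thm_C2} the VOA $\W$ is $C_2$-cofinite. This allows us to use the following results.
\begin{itemize}
\item The module category of a simple, $\Z_{\geq0}$-graded, self-contragredient, $C_2$-cofinite VOA is rigid \cite{McR26}. So $\UU=\Rep(\W)$ is a braided finite tensor category.
\item $A=\V$ is a commutative algebra in $\UU$, and its local modules form the braided category $\CC=\Rep(\V)$ \cite{HKL,CKM}. The latter is a non-degenerate braided fusion category \cite{Hu08}.
\item Since $A$ is simple, the category $\BB=\UU_A$ of all $A$-modules is a finite tensor category, see \cite{CSZ,SY} and \cite[Theorem 1.2]{CMSY}. Its objects are the \emph{twisted $\V$-modules over $\W$}.
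\item The inclusion $\CC\subset\BB$ and the induction functor $F=A\otimes-:\UU\to\BB$ lift to the Drinfeld center of $\BB$. If $\UU$ has trivial M\"uger center, then $\UU$ is equivalent to the relative center $\mathcal{Z}_\CC(\BB)$ \cite[Corollary 3.8]{CLR23}.
\end{itemize}

\subsection{Extensions and screenings}

For $M\in\BB$ with action $m_M$, put
\[ \delta_M=m_M\circ(c_{M,A}\,c_{A,M}-\id):\ A\otimes M\to M . \]
It measures the monodromy of the twisted vertex operators, and it vanishes exactly when $M$ is local. Let $0\to N\to M\to A\to0$ be an extension with $N\in\CC$. Then $\delta_M$ factors through a morphism $\delta:A\otimes A\to N$. Let $D_M:A\to N$ be the restriction of $\delta$ to $A\otimes\one$.

\begin{lemma}\label{lm_ext}
The map $M\mapsto D_M$ is an isomorphism $\Ext^1_\BB(A,N)\cong\Der(N)$.
\end{lemma}
\begin{proof}
The morphisms $m_M$ and $m_Mc_{M,A}c_{A,M}$ are two unital actions of $A$ that commute in the braided sense. In element notation, their associativity gives $\delta(a,b)=D_M(ab)-aD_M(b)$, and their commutativity gives $\delta(a,b)=D_M(a)b$. So $D_M$ is a derivation, and it vanishes on the unit $\W$. If $D_M=0$, then $M$ is local, and the extension splits because $\CC$ is semisimple. The construction is compatible with Baer sums, so the map is injective.

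By Lemma \ref{lm_derivations} it remains to realize a screening operator $\zem_s$ that vanishes on $\W$. Following \cite{Li97,AM09a,Hu10}, define on the vertex algebra $\V\oplus N$
\[ \Delta(z)=1+s_{(0)}\log z+\sum_{n\geq1}\frac{(-1)^{n+1}}{n}s_{(n)}z^{-n},\qquad \widetilde Y(a,z)=Y(\Delta(z)a,z)\quad(a\in\V). \]
The commutator formula gives $\Delta(z)Y(a,y)=Y(\Delta(z+y)a,y)\Delta(z)$. Consequently
\[ \widetilde Y(a,z+y)\widetilde Y(b,z)=\widetilde Y(Y(a,y)b,z) \]
for real $z>y>0$. No logarithm occurs for $a\in\W$, and $L_0$ changes by a nilpotent operator. So $\widetilde Y$ makes $\V\oplus N$ into a $\W$-module $M$. It is moreover a unital associative intertwining operator $\V\times M\to M$, that is, an $A$-module structure \cite{CKM}. The action on the submodule $N$ and on the quotient $\V$ is not deformed. The logarithmic term gives $D_M=\pm2\pi\mathrm{i}\,\zem_s$.
\end{proof}

Let $0\to X\to\E\to A\to0$ be the extension that corresponds to $(\zem_{s_1},\dots,\zem_{s_r})$.

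\subsection{A generation statement}

\begin{lemma}\label{lm_galois}
Let $\BB'\subset\BB$ be the smallest full subcategory that contains $\CC$ and $\E$ and is closed under direct sums, subquotients, tensor products and duals. Then $\BB'=\BB$. In particular every simple object of $\BB$ is local. Moreover $\UU$ has trivial M\"uger center.
\end{lemma}
\begin{proof}
The kernel of $D_\E$ is $\W$, which is the unit object of $\UU$. Hence:
\begin{equation}\label{eq_kernel}
\text{if } f:Z\to A \text{ satisfies } \delta_\E\circ(f\otimes\id)=0, \text{ then } f \text{ factors through }\one .
\end{equation}

Let $\DD$ be the category of objects of $\BB$ with a half-braiding against $\BB'$. This is a finite tensor category \cite[Section 4]{Sh19}, and $F$ lifts to a tensor functor $\UU\to\DD$. A morphism $F(Z)\to A$ in $\BB$ corresponds to a morphism $f:Z\to A$ in $\UU$. It commutes with the half-braiding against $M$ exactly when $\delta_M\circ(f\otimes\id)=0$. So \eqref{eq_kernel} gives $\Hom_\DD(F(Z),A)=\Hom_\UU(Z,\one)$. By rigidity, $\UU\to\DD$ is fully faithful. Its essential image is therefore closed under subquotients \cite[Section 6.3]{EGNO}.

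Let $M\in\BB'$, and regard it as an object of $\UU$. Let $H$ be the largest quotient of $F(M)$ that lies in $\BB'$. By adjunction, taking this largest quotient commutes with tensoring by objects of $\BB'$ on either side. So the half-braiding descends to $H$, and $H=F(M'')$ for a quotient $M\to M''$ in $\UU$. The action $F(M)\to M$ factors through $H$, which means that $\id_M$ factors through $M''$. Thus $M''=M$ and $F(M)\in\BB'$.

The tensor subcategory $\UU'=\{Z\mid F(Z)\in\BB'\}$ therefore contains $\E$ and all local modules. Suppose that $Z$ centralizes $\UU'$. Then $F(Z)$ is local and lies in the M\"uger center of $\CC$, so $F(Z)\cong A^{\oplus n}$. By \eqref{eq_kernel} this isomorphism is induced by a morphism $Z\to\one^{\oplus n}$. The latter is an isomorphism, since $F$ is exact and faithful.

So the centralizer of $\UU'$ is trivial, and hence so is the M\"uger center of $\UU$. The dimension formula for centralizers \cite[Section 4]{Sh19} now gives $\UU'=\UU$. Every $A$-module is a quotient of an induced one, so $\BB'=\BB$.
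\end{proof}

\subsection{The splitting functor}

We need an exact tensor functor $\BB\to\CC$ that splits the inclusion. The passage to the socle-graded object considered in \cite[Lemma 4.4]{CLR23} is not exact, so we use the charge grading instead.

\begin{lemma}\label{lm_splitting}
There is a Hopf algebra $\Nich=\one\oplus\Nich_+$ in $\CC$ and a tensor equivalence $\BB\cong\Rep(\Nich)(\CC)$ that respects the central embeddings of $\CC$. The Hopf algebra is graded by $L^*$, the degrees of $\Nich_+$ lie in an open half-space, and $\Hom_\CC(\Nich_+/\Nich_+^2,N)=\Der(N)$ compatibly with charges.
\end{lemma}
\begin{proof}
Let $P$ be the projective cover of the unit of $\BB$. Define $\spl:\BB\to\CC$ by $\Hom_\CC(N,\spl M)=\Hom_\BB(P\otimes N,M)$. This $\CC$-module functor is exact and is the identity on $\CC$. By Lemma \ref{lm_galois}, $\spl M$ is isomorphic to the direct sum of the composition factors of $M$. By \cite[Section 7.10]{EGNO}, $\spl$ identifies the $\CC$-module category $\BB$ with the modules over the algebra $\Nich=\spl P$. Its augmentation ideal $\Nich_+$ is nilpotent, and $\Hom_\CC(\Nich_+/\Nich_+^2,N)=\Der(N)$ by Lemma \ref{lm_ext}.

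Since $\CC$ is central, the $k$-fold relative tensor power of $\BB$ over $\CC$ is defined. It is the category of modules over the braided tensor power $\Nich^{\otimes k}$, see \cite{DSS19}. The $\CC$-multilinear automorphisms of the functor $\spl M_1\otimes\dots\otimes\spl M_k$ that are trivial on the unit objects therefore form the unipotent group
\[ G_k=1+\Hom_\CC\big(\one,(\Nich^{\otimes k})_+\big). \]
The functor $\spl(M_1\otimes M_2)$ is given by tensoring with the right $\Nich^{\otimes2}$-module $\spl(P\otimes P)$. The top of this module is $\one$, so it is a quotient of $\Nich^{\otimes2}$ by Nakayama's lemma. Both objects have the same length, so they are isomorphic. Hence the normalized $\CC$-bilinear isomorphisms
\[ J:\ \spl M_1\otimes\spl M_2\longrightarrow\spl(M_1\otimes M_2) \]
form a nonempty $G_2$-torsor. The failure of $J$ to be associative is an element $\Phi_J\in G_3$.

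Choose $\eta\in\h$ near $\beta$ such that $(\eta,-)$ is injective on $L^*$ and positive on the finitely many charges in Lemma \ref{lm_derivations}. The automorphism $e^{\eta_0}$ of $\V$ preserves $\omega$ and $\W$. Twisting by it gives a tensor autoequivalence $\Theta$ of $\BB$ that respects the central structure of $\CC$. On local modules the operators $e^{\eta_0}$ identify $\Theta$ with the identity.

Choose an isomorphism $\Theta P\cong P$ over the unit. Then $\Theta$ is given by an algebra automorphism $\theta$ of $\Nich$, and it acts compatibly on the groups $G_k$ and on the torsor. Under Lemma \ref{lm_ext} it acts on $\Der(N)$ by conjugation with $e^{\pm\eta_0}$. After possibly inverting $\Theta$, the automorphism $\theta$ therefore acts on the part of $\Nich_+/\Nich_+^2$ of charge $\gamma$ by $e^{(\eta,\gamma)}>1$. It follows that all eigenvalues of $\theta$ on $(\Nich^{\otimes k})_+$ are greater than $1$.

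Filter $G_k$ by the powers of the augmentation ideal. The map $\theta-1$ is invertible on the successive quotients. So $\theta$ fixes a point $J$ of the torsor, and it fixes only the identity of $G_3$. For this $J$ the element $\Phi_J$ is fixed, hence trivial.

Thus $(\spl,J)$ is a tensor functor over $\CC$. It makes $\Nich$ a bialgebra with $\BB\cong\Rep(\Nich)(\CC)$, and $\theta$ is a bialgebra automorphism. The generalized eigenspaces of $\theta$ give the grading. A connected graded bialgebra has an antipode.
\end{proof}

\subsection{Main theorem of this section}

\begin{theorem}\label{thm_KL}
The Nichols algebra $\NichOf(X)$ is finite-dimensional, and
\[ \BB\cong\Rep(\Nich)(\CC),\qquad \Rep(\W)\cong\YD{\Nich}(\CC) \]
as tensor categories and as braided tensor categories, respectively. If the screenings are non-resonant, then $\Nich=\NichOf(X)$.
\end{theorem}
\begin{proof}
By Lemmas \ref{lm_galois} and \ref{lm_splitting}, $\UU$ is the relative center of $\Rep(\Nich)(\CC)$. This is $\YD{\Nich}(\CC)$ by \cite[Lemma 6.3]{CLR23}.

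The screenings define a graded morphism $\Nich_+\to X$ that vanishes on $\Nich_+^2$. It is onto because they are linearly independent, and $\E$ is the quotient of $\Nich$ by its kernel. By the universal property of the quantum shuffle algebra, it extends to a graded Hopf algebra morphism
\[ \iota:\ \Nich\longrightarrow\bigoplus_{n\geq0}X^{\otimes n}. \]
Recall that $\NichOf(X)$ is the subalgebra of the shuffle algebra generated by $X$.

If $\iota$ were not injective, its kernel would contain a nonzero primitive subobject, since $\Nich$ is connected. This subobject generates a Hopf ideal that annihilates $\E$ and $\CC$, hence all of $\BB'=\BB$. That is impossible, so $\iota$ is injective. Taking the terms of lowest tensor degree in $\iota(\Nich)$ gives a subalgebra of finite length that contains $X$. So $\NichOf(X)$ has finite length.

Now let the screenings be non-resonant. Suppose the simple object $N$ occurs with charge $\gamma$ in $\Nich_+/\Nich_+^2$. By Lemma \ref{lm_derivations}, $N$ contains a nonzero vector of weight one and charge $\gamma$. So $N$ does not occur with charge $\gamma$ in $X^{\otimes n}$ for any $n\geq2$. Hence $\iota$ maps the corresponding isotypic component of $\Nich_+$ into $X$. These components generate $\Nich$, and together they map onto $X$. Therefore $\iota(\Nich)=\NichOf(X)$.
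\end{proof}

\section{Lattice vertex algebras}

\subsection{Admissible bases}

Let $\V=V_L$, and let $\alpha_1,\dots,\alpha_r\in L^*$ be a basis of $\h$. The conditions $h(\alpha_i)=1$ determine $Q$, and we assume $Q\in L^*$. We take $s_i=e^{\alpha_i}\in V_{\alpha_i+L}$. Then $\NichOf(X)$ is the Nichols algebra of diagonal type with braiding matrix $q_{ij}=e^{\pi\mathrm{i}(\alpha_i,\alpha_j)}$.

\begin{definition}\label{def_admissible}
The basis is \emph{regular} if $(\alpha_i,\alpha_i)=2/p_i$ with integers $p_i\geq2$, and $p_i(\alpha_i,\alpha_j)\notin\Z_{>0}$ for $i\neq j$. The $i$-th \emph{reflection} of a regular basis is
\[ \alpha_i\mapsto-\alpha_i,\qquad \alpha_j\mapsto\alpha_j+m_{ij}\alpha_i,\qquad
m_{ij}=\begin{cases}-p_i(\alpha_i,\alpha_j)&\text{if this is an integer,}\\ p_i-1&\text{otherwise.}\end{cases} \]
The basis is \emph{admissible} if it and all its iterated reflections are regular.
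\end{definition}

These are the reflections of the Weyl groupoid of $(q_{ij})$ \cite{Heck06}. The $i$-th reflection replaces $Q$ by $Q+(p_i-1)\alpha_i$.

We work in $\Pi=\bigoplus_{\lambda\in\h}\pi_\lambda$ with the standard intertwining operators of the Heisenberg algebra. On each pair of Fock modules, the vertex operators of $V_L$ and its modules differ from these by a nonzero constant. The \emph{symbol} $c_a(\lambda)$ of $a\in\pi_\mu$ is the coefficient of $e^{\lambda+\mu}$ in $Y(a,1)e^\lambda$. It is a polynomial in $\lambda$. For a subalgebra $\A$ and a vector $v$, the span of the coefficients of all $Y(a,z)v$ with $a\in\A$ is an $\A$-submodule, which we denote by $\A v$.

\begin{lemma}\label{lm_exponentials}
Let $S\subset\h$ be closed under addition and span $\h$. A nonzero charge-graded subspace of $\Pi$ that is stable under the modes of all $e^\beta$, $\beta\in S$, contains $e^{\mu+\beta}$ for some $\mu$ and all $\beta\in S$.
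\end{lemma}
\begin{proof}
Choose a nonzero vector $v\in\pi_\mu$ in the subspace whose Heisenberg level is minimal. By \eqref{eq_vertexop}, the leading coefficient of $Y(e^\beta,z)v$ has smaller level unless $\beta_nv=0$ for all $n>0$. So $v$ is a multiple of $e^\mu$, and this leading coefficient is a multiple of $e^{\mu+\beta}$.
\end{proof}

\subsection{The reflection isomorphism}

We begin in rank one. Let $(\alpha,\alpha)=2/p$ with $p\geq2$, and write $[x]=xp\alpha/2$, so that $([x],\alpha)=x$. Let $\A^\pm$ be the kernel of the screening $e^{\pm\alpha}$ on $\bigoplus_{n\in\Z}\pi_{[n]}$. Let $\omega^\pm$ be the conformal vector for which $e^{\pm\alpha}$ has weight one. Then $e^{[x]}$ has weight
\[ h^\pm(x)=\frac{(px\pm(p-1))^2-(p-1)^2}{4p}. \]
The polynomial $g(x)=\binom{px+2p-2}{p-1}$ is positive for $x>-1$.

\begin{lemma}\label{lm_rankone}
There is an isomorphism $\sigma:\A^-\to\A^+$ that preserves charges and conformal vectors and has the following properties.
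\begin{enumerate}[a)]
\item If $a\in\A^-$ has charge $[-n]$ with $n\geq0$, then
\[ c_{\sigma a}([x])=c_a\big([x]+(p-1)\alpha\big)\prod_{j=1}^ng(x-j). \]
\item Let $x>-1$. If $px\notin\Z$, put $m=p-1$ and $\ell=0$. Otherwise write $x=n-m/p$ with integers $n\geq0$ and $0\leq m\leq p-1$, and put $\ell=n(p-1-m)$. There is a vector $v\in\pi_{[x]+m\alpha}$ of level $\ell$ and a $\sigma$-linear isomorphism $\A^-v\to\A^+e^{[x]}$ that sends $v$ to $e^{[x]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $\A^\pm$ contains the Virasoro primary vectors
\[ a^\pm=e^{[\pm1]},\qquad b^\pm=(e^{[\mp2]})_{(0)}e^{[\pm1]},\qquad H^\pm=(e^{[\mp2]})_{(0)}e^{[\pm2]}. \]
Computing $\Res_yy^{-kp}(1+y)^{\mp px}$ for $k=1,2$ shows that their symbols at $[x]$ are
\[ 1,\qquad\binom{\mp px}{p-1},\qquad\binom{\mp px}{2p-1}. \]
The charge zero part of $\A^\pm$ is the singlet algebra. It and its Zhu algebra are generated by $\omega^\pm$ and $H^\pm$ \cite{Ad03}. Since $\binom{-p}{p-1}\neq0$, the vacuum is a product of $a^\pm$ and $b^\pm$, in either order. So by associativity $\A^\pm$ is generated by $\omega^\pm,H^\pm,a^\pm,b^\pm$.

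a) Let $px\notin\Z$. For $n\in\Z$, the module $\pi_{[x+n]+(p-1)\alpha}$ with $\omega^-$ and the module $\pi_{[x+n]}$ with $\omega^+$ are irreducible Virasoro Verma modules of the same lowest weight \cite{FF90}. Let $R$ be the sum of the isomorphisms between them given by
\[ e^{[x+n]+(p-1)\alpha}\mapsto\rho_n\,e^{[x+n]},\qquad \rho_0=1,\quad \rho_{n+1}=\rho_n/g(x+n). \]
A primary field between irreducible Verma modules is determined by its lowest matrix coefficient. We have $[x]+(p-1)\alpha=[x+(2p-2)/p]$ and $\binom{-y}{k}=(-1)^k\binom{y+k-1}{k}$. Comparing symbols, we see that $R$ carries the fields of $\omega^-,H^-,b^-,a^-$ to the fields of
\[ \omega^+,\quad -H^+,\quad a^+,\quad(-1)^{p-1}b^+ . \]
Both algebras act faithfully, and the field of a product is determined by the fields of its factors. So this assignment extends to an isomorphism $\sigma$, which does not depend on $x$, and $R$ is $\sigma$-linear. This proves a) for $px\notin\Z$, and hence for all $x$, because both sides are polynomials.

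b) If $px\notin\Z$, restrict $R$. Otherwise put $\lambda=[-m/p]=-m\alpha/2$. By Lemma \ref{lm_exponentials}, every nonzero graded submodule of $\A^+e^\lambda$ contains $e^{\lambda+[k]}$ for large $k$. Since $g(j-m/p)\neq0$ for $j\geq0$, applying $b^+$ repeatedly shows that it contains $e^\lambda$. So $\A^+e^\lambda$ is simple as a graded module. By symmetry, so is $\A^-e^{-\lambda}$.

The vectors $e^\lambda$ and $e^{-\lambda}$ have the same weight, and the zero modes of $H^\pm$ act on them by $\binom{m}{2p-1}=0$. So they define the same character of the Zhu algebra of the singlet. The pair $(e^{-\lambda},e^\lambda)$ therefore generates a proper submodule of $\A^-e^{-\lambda}\oplus\A^+e^\lambda$, which must be the graph of an isomorphism. Let $v$ be the preimage of $e^{[x]}=e^{\lambda+[n]}$. It has charge $[x]+m\alpha$ and level $h^+(n-m/p)-h^-(n+m/p)=\ell$.
\end{proof}

We return to arbitrary rank. Suppose that $(\alpha_j,\alpha_j)=2/p_j$ with integers $p_j\geq2$ for all $j$, and fix $i$. By the Cauchy--Schwarz inequality, $|(\alpha_i,\alpha_j)|<1$ for $j\neq i$. Let $v_j$ be the vector of Lemma \ref{lm_rankone} b) for $\alpha=\alpha_i$ and $x=(\alpha_i,\alpha_j)$. Let $\alpha_j^\perp$ be the component of $\alpha_j$ orthogonal to $\alpha_i$, and put
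\[ s_i'=e^{-\alpha_i},\qquad s_j'=v_j\otimes e^{\alpha_j^\perp}\quad(j\neq i). \]
These vectors are primary of weight one for the background charge $Q+(p_i-1)\alpha_i$, and their charges form a basis. If the original basis is regular, they are the exponentials of its $i$-th reflection, up to scalars.

\begin{lemma}\label{lm_reflection}
The map $\sigma\otimes\id$ is a charge-preserving isomorphism of VOAs from the joint kernel of the $\zem_{s_j'}$ in $V_L$ onto $\W$.
\end{lemma}
\begin{proof}
Decompose $\Pi$ according to $\h=\R\alpha_i\oplus\alpha_i^\perp$. Since $\sigma\otimes\id$ preserves charges, it is compatible with the cocycle of $V_L$. So it restricts to an isomorphism $\ker\zem_{s'_i}\to\ker\zem_{s_i}$. By Lemma \ref{lm_rankone} b), the modules generated by $s_j'$ and $s_j$ over these two algebras are isomorphic, with $s_j'\mapsto s_j$. Formula \eqref{eq_screening} involves only these modules, so the remaining kernels correspond as well.
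\end{proof}

\subsection{An obstruction to simplicity}

\begin{lemma}\label{lm_norm}
Let $\W\subset V_L$ be a simple kernel of screenings as in Assumption \ref{setting}. If one of the screenings is an exponential $e^\gamma$, then $(\gamma,\gamma)=2/p$ for an integer $p\geq2$.
\end{lemma}
\begin{proof}
Put $\varpi=\gamma/(\gamma,\gamma)$, and let $\A$ be the kernel of $\zem=(e^\gamma)_{(0)}$ on the rank one algebra $\bigoplus_{n\in\Z}\pi_{n\varpi}$. Since $\one\in\W e^{k\beta}$ for all $k\geq0$, we have $\one\in\A e^{n\varpi}$ for arbitrarily large $n$.

Suppose first that $(\gamma,\gamma)\in\Z$. Then $\zem$ acts on $\bigoplus_n\pi_{n\varpi}$ and commutes with $\A$ up to signs. For large $n$ it sends $\gamma_{-k}e^{n\varpi-\gamma}$, where $k=n-(\gamma,\gamma)+1$, to a nonzero multiple of $e^{n\varpi}$. Hence $\one\in\zem(\pi_{-\gamma})$. This requires $h(-\gamma)=(\gamma,\gamma)-1\leq0$, so $(\gamma,\gamma)=1$.

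Otherwise $(\gamma,\gamma)=2p'/p$ with coprime integers $p\geq3$ and $p'\geq1$. By Lemma \ref{lm_exponentials}, every nonzero graded submodule of $\A$ contains $\one$. So the charge zero part $\A_0\subset\pi_0$ is a simple VOA. It has no vectors of weight one, so it carries a nondegenerate invariant form \cite{Li94}.

The Virasoro subalgebra of $\pi_0$ is the universal one, of central charge $1-6(p-p')^2/pp'$. If $p'\geq2$, it has a nonzero proper ideal $I$, and $I\subset I^\perp$. Then every composition factor of $I$ occurs a second time in $\A_0/I^\perp$, which is the contragredient of $I$. But $\pi_0$ has the character of a Verma module, and these are multiplicity-free \cite{FF90}. Hence $p'=1$.
\end{proof}

\subsection{Main theorem of this section}

\begin{theorem}\label{thm_lattice}
The following are equivalent.
\begin{enumerate}[(1)]
\item $\W$ is simple.
\item The basis $\alpha_1,\dots,\alpha_r$ is admissible.
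\item $\NichOf(X)$ is finite-dimensional, $\W$ is $C_2$-cofinite, self-contragredient and of CFT type, and $\Rep(\W)\cong\YD{\NichOf(X)}(\Rep V_L)$ as braided tensor categories.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (3) implies (1).

\medskip\noindent\emph{(1) implies (2).}
By Lemma \ref{lm_reflection} it suffices to show that the basis is regular. Lemma \ref{lm_norm} gives the condition on the norms. Suppose that $p_i(\alpha_i,\alpha_j)\in\Z_{>0}$ for some $j\neq i$. Then $(\alpha_i,\alpha_j)=1-m/p_i$ with $1\leq m\leq p_i-1$.

Let $\W^{(i)}\cong\W$ be the joint kernel of the reflected screenings. The vector $s=s_j'$ has charge $\gamma=\alpha_j+m\alpha_i$ and level $\ell=p_i-1-m$. It is killed by the positive modes of $\alpha_i^\perp$. By Lemma \ref{lm_cone} we can choose $\beta\in L$ with $e^\beta\in\W^{(i)}$ and $(\beta,\gamma)\geq\ell$. By simplicity there is $w\in\W^{(i)}$ of charge $-\beta$ with $c_w(\beta)\neq0$.

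For $\lambda\in L\cap\gamma^\perp$ the series $Y(s,z)e^{\beta\pm\lambda}$ are regular, so $\zem_se^{\beta\pm\lambda}=0$. For a Zariski dense set of such $\lambda$ we have $c_w(\beta\pm\lambda)\neq0$, and then $\zem_se^{\pm\lambda}=0$. Hence $\zem_s$ kills all currents in $\gamma^\perp$ and commutes with their modes.

Choose $\eta\perp\alpha_i$ with $(\eta,\gamma)\neq0$. Then $\zem_s(\eta_{-1}\one)=-(\eta,\gamma)s$, so $s$ is also killed by the positive modes of $\gamma^\perp$. Since $\gamma^\perp+\alpha_i^\perp=\h$, we get $\ell=0$. Thus $s$ is a multiple of $e^\gamma$, and $(\gamma,\gamma)=(\alpha_j,\alpha_j)+2(p_i-1)>1$. This contradicts Lemma \ref{lm_norm}.

\medskip\noindent\emph{(2) implies (1) and (3).}
All vectors in reflected bases lie in $L^*$ and have norm at most one. So there are only finitely many such bases.

Each of them is obtuse. This is clear for a pair with $p_i(\alpha_i,\alpha_j)\in\Z$. For any other pair, $(\alpha_i,\alpha_j)\geq0$ would make the norm of $\alpha_j+(p_i-1)\alpha_i$ greater than one. Since $(-Q,\alpha_i)=1-1/p_i>0$, it follows that $-Q$ is a nonnegative combination of the $\alpha_i$.

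Let $\mu\in L$. A reflection at a basis vector $\alpha_i$ with $(\mu,\alpha_i)<0$ strictly decreases $(\mu,Q)$. After finitely many such reflections we reach a basis for which $\mu$ is \emph{dominant}, that is, pairs nonnegatively with all basis vectors. Its background charge $Q'$ satisfies $(\mu,Q')\leq0$. By Lemma \ref{lm_reflection}, the charge $\mu$ part of $\W$ therefore has weights at least $\frac12(\mu,\mu)$. So $\W$ is of CFT type.

Let $\beta\in L$ be a positive multiple of $-Q$, and apply this procedure to $\mu=-\beta$. Let $\gamma_1,\dots,\gamma_N$ be the vectors at which we reflect, so that $n_k=(\beta,\gamma_k)>0$. Let $Q=Q^{(0)},\dots,Q^{(N)}$ be the successive background charges. The last kernel contains $e^{-\beta}$. Let $w\in\W$ be its image under the isomorphisms of Lemma \ref{lm_reflection}. By Lemma \ref{lm_rankone} a),
\begin{equation}\label{eq_product}
c_w(\beta)=\prod_{k=1}^N\ \prod_{j=0}^{n_k-1}g_k(x_k+j),\qquad x_k=(Q^{(k-1)}-Q,\gamma_k),
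\end{equation}
where $g_k$ is the polynomial $g$ that belongs to $\gamma_k$. We have $(Q^{(k-1)},\gamma_k)=\frac12(\gamma_k,\gamma_k)-1$ and $(Q,\gamma_k)<0$. So $x_k>-1$, and every factor in \eqref{eq_product} is positive. Hence $\one\in\W e^\beta$.

Being of CFT type, $\W$ has a unique maximal ideal. It is stable under automorphisms, so it is graded by charge. If it were nonzero, Lemma \ref{lm_exponentials} for the dominant elements of $L$ would show that it contains $e^\beta$ for a large multiple $\beta$ of $-Q$. It would then contain $\one$. So $\W$ is simple.

No nonzero current in $\C\otimes\h$ is killed by all screenings, and $L_1$ preserves charge. Hence $L_1\W_1=0$, and $\W$ is self-contragredient \cite{Li94}. For $\gamma=\alpha_{i_1}+\dots+\alpha_{i_n}$ with $n\geq2$ we have
\[ h(\gamma)=\tfrac12(\gamma,\gamma)+\sum_k(1-1/p_{i_k})>1, \]
so the screenings are non-resonant. Theorems \ref{thm_C2} and \ref{thm_KL} now give (3).
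\end{proof}

\section{Examples}\label{sec_examples}

In the first three examples, $L$ is any even lattice of full rank with $\alpha_i,Q\in L^*$. The central charge is $c=r-12(Q,Q)$.

\begin{example}[Lie algebras]
Take the simple roots of a simple Lie algebra, scaled so that long roots have norm $2/p$ with $p\in\Z_{\geq2}$. The numbers $p_i(\alpha_i,\alpha_j)$ are the Cartan integers, so all reflections are isometries and the basis is admissible. In the simply-laced case $\W$ is the algebra of \cite{FT10,Su21}, up to the choice of $L$.
\end{example}

\begin{example}[Type $\mathfrak{sl}(n|1)$]
Let $p\in\Z_{\geq2}$. Take orthogonal vectors $\epsilon_1,\dots,\epsilon_n$ of norm $1/p$ and $\delta$ of norm $1-1/p$. For any ordering of these $n+1$ vectors, the differences of consecutive ones form a regular basis of their span. A reflection exchanges two neighbours, so these bases are admissible.
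\end{example}

\begin{example}[Sporadic cases]
Each entry of the table is a complete orbit of Gram matrices under reflections, up to renumbering. We list the norms first, and then $(\alpha_1,\alpha_2)$, followed in rank three by $(\alpha_2,\alpha_3)$ and $(\alpha_1,\alpha_3)$. The names of the Nichols algebras follow \cite{AA17}.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|l|r|r}
\text{type}&\text{Gram matrices}&\dim\NichOf(X)&c\\ \hline
\mathfrak{osp}(3|2)&(1,\frac23;-\frac23),\ (1,\frac13;-\frac13)&72&-55\\
\mathfrak{ufo}(8)&(\frac23,\frac23;-\frac7{12}),\ (\frac23,1;-\frac34),\ (\frac16,1;-\frac14)&432&-126\\
\mathfrak{brj}(2;5)&(1,\frac25;-\frac35),\ (1,\frac15;-\frac25)&40000&-364\\
\mathfrak{g}(2,3)&(1,1,1;-\frac23,-\frac23,0),\ (\frac23,1,\frac23;-\frac13,-\frac13,-\frac13),&10368&-150\\
&(1,\frac23,1;-\frac13,-\frac23,0),\ (1,\frac13,1;-\frac13,-\frac13,0)&&
\end{array}
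\]
All these matrices are positive definite and regular. So each row gives a simple $C_2$-cofinite VOA of CFT type whose modules are the Yetter--Drinfeld modules over the indicated Nichols algebra.
\end{example}

\begin{example}[A non-pointed case]
Let $m\geq1$, and let $\V$ be the even part of the tensor product of $V_{\sqrt{2m+1}\,\Z}$ with a free fermion $\psi$. Take $s=\psi\otimes e^\alpha$ with $(\alpha,\alpha)=1/(2m+1)$. Then $\W$ is the even part of the $N=1$ triplet algebra, which is simple and of CFT type with $\W_1=0$ \cite{AM09b}. For $n\geq2$, vectors of charge $n\alpha$ have weight at least $\frac n2+\frac{n(n-1)}{4m+2}>1$. So Theorem \ref{thm_KL} identifies $\Rep(\W)$ with the Yetter--Drinfeld modules over $\C[x]/x^{2m+1}$ in $\Rep(\V)$.
\end{example}

\begin{thebibliography}{FGST06}
\small

\bibitem[AA17]{AA17} N. Andruskiewitsch, I. Angiono, On finite dimensional Nichols algebras of diagonal type, Bull. Math. Sci. 7 (2017).

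\bibitem[ABD04]{ABD04} T. Abe, G. Buhl, C. Dong, Rationality, regularity, and $C_2$-cofiniteness, Trans. Amer. Math. Soc. 356 (2004).

\bibitem[Ad03]{Ad03} D. Adamovi\'c, Classification of irreducible modules of certain subalgebras of free boson vertex algebra, J. Algebra 270 (2003).

\bibitem[Ad19]{Ad19} D. Adamovi\'c, Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$, Commun. Math. Phys. 366 (2019).

\bibitem[AM08]{AM08} D. Adamovi\'c, A. Milas, On the triplet vertex algebra $W(p)$, Adv. Math. 217 (2008).

\bibitem[AM09a]{AM09a} D. Adamovi\'c, A. Milas, Lattice construction of logarithmic modules for certain vertex operator algebras, Selecta Math. 15 (2009).

\bibitem[AM09b]{AM09b} D. Adamovi\'c, A. Milas, The $N=1$ triplet vertex operator superalgebras, Commun. Math. Phys. 288 (2009).

\bibitem[CKM]{CKM} T. Creutzig, S. Kanade, R. McRae, Tensor categories for vertex operator superalgebra extensions, Mem. Amer. Math. Soc. 295 (2024).

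\bibitem[CL26]{CL26} T. Creutzig, S. Lentner, Affine $\mathfrak{sl}_2$ at admissible levels and quantum $\mathfrak{sl}_{2|1}$, arXiv:2609.12895.

\bibitem[CLR23]{CLR23} T. Creutzig, S. Lentner, M. Rupert, An algebraic theory for logarithmic Kazhdan--Lusztig correspondences, arXiv:2306.11492.

\bibitem[CMSY]{CMSY} T. Creutzig, R. McRae, K. Shimizu, H. Yadav, Commutative algebras in Grothendieck--Verdier categories, rigidity, and vertex operator algebras, arXiv:2409.14618.

\bibitem[CSZ]{CSZ} K. Coulembier, M. Stroi\'nski, T. Zorman, Simple algebras and exact module categories, preprint (2025).

\bibitem[DSS19]{DSS19} C. Douglas, C. Schommer-Pries, N. Snyder, The balanced tensor product of module categories, Kyoto J. Math. 59 (2019).

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor Categories}, Amer. Math. Soc., 2015.

\bibitem[FF90]{FF90} B. Feigin, D. Fuchs, Representations of the Virasoro algebra, in: \emph{Representation of Lie groups and related topics}, Gordon and Breach, 1990.

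\bibitem[FGST06]{FGST06} B. Feigin, A. Gainutdinov, A. Semikhatov, I. Tipunin, Kazhdan--Lusztig correspondence for the representation category of the triplet $W$-algebra in logarithmic CFT, Theor. Math. Phys. 148 (2006).

\bibitem[FL22]{FL22} I. Flandoli, S. Lentner, Algebras of non-local screenings and diagonal Nichols algebras, SIGMA 18 (2022).

\bibitem[FT10]{FT10} B. Feigin, I. Tipunin, Logarithmic CFTs connected with simple Lie algebras, arXiv:1002.5047.

\bibitem[GN]{GN} T. Gannon, C. Negron, Quantum $SL(2)$ and logarithmic vertex operator algebras at $(p,1)$-central charge, arXiv:2104.12821.

\bibitem[Heck06]{Heck06} I. Heckenberger, The Weyl groupoid of a Nichols algebra of diagonal type, Invent. Math. 164 (2006).

\bibitem[HKL]{HKL} Y.-Z. Huang, A. Kirillov, J. Lepowsky, Braided tensor categories and extensions of vertex operator algebras, Commun. Math. Phys. 337 (2015).

\bibitem[Hu08]{Hu08} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, Commun. Contemp. Math. 10 (2008).

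\bibitem[Hu10]{Hu10} Y.-Z. Huang, Generalized twisted modules associated to general automorphisms of a vertex operator algebra, Commun. Math. Phys. 298 (2010).

\bibitem[Len21]{Len21} S. Lentner, Quantum groups and Nichols algebras acting on conformal field theories, Adv. Math. 378 (2021).

\bibitem[Len25]{Len25} S. Lentner, A conditional algebraic proof of the logarithmic Kazhdan--Lusztig correspondence, arXiv:2501.10735.

\bibitem[Li94]{Li94} Haisheng Li, Symmetric invariant bilinear forms on vertex operator algebras, J. Pure Appl. Algebra 96 (1994).

\bibitem[Li97]{Li97} Haisheng Li, The physics superselection principle in vertex operator algebra theory, J. Algebra 196 (1997).

\bibitem[Li99]{Li99} Haisheng Li, Some finiteness properties of regular vertex operator algebras, J. Algebra 212 (1999).

\bibitem[LS24]{LS24} H. Li, S. Sugimoto, A Lie algebraic pattern behind logarithmic CFTs, arXiv:2409.07381.

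\bibitem[Ma00]{Ma00} O. Mathieu, Classification of irreducible weight modules, Ann. Inst. Fourier 50 (2000).

\bibitem[McR26]{McR26} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

\bibitem[Mi04]{Mi04} M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, Duke Math. J. 122 (2004).

\bibitem[Mi15]{Mi15} M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, Commun. Math. Phys. 335 (2015).

\bibitem[MSV99]{MSV99} F. Malikov, V. Schechtman, A. Vaintrob, Chiral de Rham complex, Commun. Math. Phys. 204 (1999).

\bibitem[S11]{S11} A. Semikhatov, Virasoro central charges for Nichols algebras, in: \emph{Conformal Field Theories and Tensor Categories}, Springer, 2014.

\bibitem[Sh19]{Sh19} K. Shimizu, Non-degeneracy conditions for braided finite tensor categories, Adv. Math. 355 (2019).

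\bibitem[ST12]{ST12} A. Semikhatov, I. Tipunin, The Nichols algebra of screenings, Commun. Contemp. Math. 14 (2012).

\bibitem[ST13]{ST13} A. Semikhatov, I. Tipunin, Logarithmic $\widehat{s\ell}(2)$ CFT models from Nichols algebras I, J. Phys. A 46 (2013).

\bibitem[Su21]{Su21} S. Sugimoto, On the Feigin--Tipunin conjecture, Selecta Math. 27 (2021).

\bibitem[Su23]{Su23} S. Sugimoto, Simplicity of higher rank triplet $W$-algebras, Int. Math. Res. Not. (2023), 7169--7199.

\bibitem[SY]{SY} K. Shimizu, H. Yadav, Commutative exact algebras and modular tensor categories, preprint (2024).

\end{thebibliography}
\end{document}
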